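\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{prob}[prop]{Problem}

\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Trd}{\mathrm{Trd}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathfrak c}
\newcommand{\mo}{\mathfrak o}

\begin{document}

\title[Normal subgroups and valuations]{Normal subgroups of multiplicative groups of division algebras without valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

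\begin{abstract}
Let $D$ be a finite-dimensional noncommutative division algebra whose center is a large field, or whose degree is at most $4$. We prove that $D^\times$ has a noncentral normal subgroup with nonabelian quotient if and only if $D$ carries a nontrivial valuation.
\end{abstract}

\maketitle

\section*{Introduction}

This paper concerns normal subgroups, of arbitrary index, in the multiplicative group of a finite-dimensional division algebra. Such subgroups have three evident sources: the center, the abelianization, and valuations. We show that an algebra without valuations has only normal subgroups of the first two kinds. We prove this in all degrees over large fields, and in degrees at most $4$ over all fields.

Throughout, $k$ is a field and $D$ is a central division $k$-algebra of degree $n\ge 2$. Put
$$
G:=D^\times,
$$
and let $G'$ be its commutator subgroup. A {\em valuation} of $D$ is a homomorphism $v$ from $G$ to a totally ordered abelian group such that
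$$
v(x+y)\ge \min(v(x),v(y)),\quad\text{where}\quad v(0):=\infty.
$$
A nontrivial valuation yields noncentral normal subgroups
\begin{equation}
\label{eqn:cong}
N_\gamma:=\{1+x \mid v(x)>\gamma\},\quad \gamma\ge 0.
\end{equation}
Their intersection is trivial, so $G/N_\gamma$ is nonabelian for large $\gamma$.

Over global fields, Kneser \cite{Kneser} (for quaternions) and Platonov \cite{Platonov} asked whether the group $\mathrm{SL}_1(D)$ is simple modulo its center when $D$ has no nontrivial valuation. This question became a part of the Margulis--Platonov conjecture. Margulis proved that noncentral normal subgroups have finite index \cite{Mar79}, and settled the case $n=2$ \cite{Mar80}. The case of general $n$ was completed by Rapinchuk--Potapchik, Segev, and Segev--Seitz \cite{RP}, \cite{Segev}, \cite{SS}, using the classification of finite simple groups. The recent preprints \cite{OpenAI} treat the remaining simple algebraic groups over global fields.

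Much less is known over other fields. The simplicity theorem of Tits \cite{Tits} does not apply, since the group is anisotropic, and there is no substitute for the finiteness theorem of Margulis. The general results concern normal subgroups $N\subset G$ of {\em finite} index. In that case $G/N$ is solvable \cite{RSS}, and, under hypotheses on the commuting graph of $G/N$ and on $k$, the subgroup $N$ is open for some valuation \cite{RS}, \cite{RSS}, \cite{ERS}. These arguments use the equality $D=N-N$, which comes from the finiteness of the index. The descriptions of subgroups of arbitrary index that we know of require special ground fields: see \cite{Riehm} for local fields, \cite{Broecker} for orthogonal groups over Pythagorean fields, and \cite{Khanh} for an example over an infinite algebraic extension of $\mathbb Q$.

For the group $G$ and an arbitrary ground field, the question of Kneser and Platonov takes the following form.

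\begin{prob}
\label{prob:main}
Assume that $D$ has no nontrivial valuation. Does every noncentral normal subgroup of $G$ contain $G'$?
\end{prob}

A field $k$ is {\em large} if every irreducible curve over $k$ with a smooth $k$-point has infinitely many $k$-points \cite{Pop}. Examples are henselian, real closed and pseudo-algebraically closed fields, and all fields whose absolute Galois group is a pro-$\ell$-group \cite{CT}, \cite{Jarden}. Our main result has no restriction on the characteristic.

\begin{thm}
\label{thm:main}
Let $D$ be a central division algebra of degree $n\ge 2$ over $k$. Assume that
\begin{itemize}
\item $k$ is large, or
\item $n\le 4$.
\end{itemize}
Then exactly one of the following holds:
\begin{itemize}
\item[(V)] $D$ has a nontrivial valuation;
\item[(A)] every noncentral normal subgroup of $G$ contains $G'$.
\end{itemize}
\end{thm}

Thus a homomorphism from $D^\times/k^\times$ to any group is injective or has abelian image, unless $D$ has a nontrivial valuation. There are algebras without valuations, far from the global case, to which this applies (see Example~\ref{exam:surface}).

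For arbitrary $k$ and larger $n$ we obtain two weaker statements. The first solves Problem~\ref{prob:main} in prime power degree up to extensions of coprime degree.

\begin{coro}
\label{coro:local}
Assume that $D$ has no nontrivial valuation and that $n$ is a power of a prime $\ell$. Let $g\in G\setminus k^\times$ and $h\in G'$. Then there is a finite extension $k'|k$ of degree prime to $\ell$ such that $h$ is a product of conjugates of $g^{\pm1}$ in $(D\otimes_k k')^\times$.
\end{coro}

The second is an anisotropic counterpart of the theorem of Tits. It applies, in particular, to symbol algebras of any degree.

\begin{thm}
\label{thm:kummer}
Assume that $D$ has no nontrivial valuation. Let $b\in D\setminus k$ be such that
\begin{itemize}
\item $k(b)|k$ is a separable quadratic extension, or
\item $b^r\in k$, where $k$ contains a primitive $r$-th root of unity.
\end{itemize}
Then the commutators $bxb^{-1}x^{-1}$, $x\in G$, generate a noncentral normal subgroup of $G$ which is contained in every noncentral normal subgroup.
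\end{thm}

We do not solve Problem~\ref{prob:main} for $n\ge 5$ over general fields. Moreover, we only treat subgroups which are normal in $G$, so we do not claim that $G'$ is simple modulo its center.

The proof is elementary, and goes as follows. Let $N\subset G$ be a noncentral normal subgroup, and let $Z\subseteq G$ be the preimage of the center of $G/N$. Suppose that some separable element $b$ does not lie in $Z$. We attach to $b$ a sequence of cyclic $D[t]$-modules and color their generators by elements of $G/N$. The operators $t-a$, $a\in Z$, preserve the colors (Section~\ref{sect:colorings}). There are then two steps.
\begin{itemize}
\item Suppose that a noncentral word in these operators becomes trivial at the closed point $t=b$. Its leading term at this point generates an additive group of color-preserving transformations, stable under conjugation. If $D$ has no valuation, this group is so big (Section~\ref{sect:additive}) that $b\in Z$.
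\item Such words exist for enough elements $b$ (Sections~\ref{sect:relations} and \ref{sect:reflections}). Only this step uses the hypothesis on $k$ or $n$.
\end{itemize}

Several ingredients come from earlier work. The invariance of colors extends an observation of Segev \cite[Remark 2.2]{Segev}: $a-b$ commutes with $b$ modulo $N$, for $a\in N$. We prove it with Ore's factorization theory \cite{Ore}. The device of reading a homomorphism of a multiplicative group as a coloring, in order to produce a valuation, is used for commutative fields in \cite{BRT}. Colorings by finite quotients of unitary groups, and their invariance under elementary transformations, appear in \cite{OpenAI}. The passage to the leading term is an algebraic version of a Thompson--Wielandt type argument for groups acting on trees (cf.\ \cite{BM}). In Section~\ref{sect:additive} we use Razmyslov's method of absorbing traces in Capelli polynomials (see \cite{Rowen}).

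\section{Density and valuations}
\label{sect:prelim}

We write $[x,y]=xy-yx$, and denote by $\Trd$ and $\Nrd$ the reduced trace and norm. The {\em eigenvalues} of $x\in D$ are those of its image in $D\otimes_k\bar k\simeq \mathrm M_n(\bar k)$. We call $x$ {\em separable} if $k(x)|k$ is separable.

By Wedderburn's theorem, $k$ is not algebraic over a finite field. In particular, $k$ is infinite, finite-dimensional $k$-vector spaces are irreducible in the Zariski topology, and $G$ is Zariski dense in $\GL_n(\bar k)$. A property holds for a {\em general} element of such a space if it holds on a nonempty Zariski open subset. We will use three standard facts:
\begin{itemize}
\item[(G)] Let $E\subseteq D$ be a $k$-subalgebra. A subgroup of $E^\times$ containing a nonempty open subset $U$ equals $E^\times$. Indeed, $U\cap xU^{-1}\ne\emptyset$ for all $x\in E^\times$.
\item[(F)] Consider a regular map from a nonempty open subset of a $k$-vector space to an affine space over an extension of $k$. If it takes finitely many values on $k$-points, then it is constant.
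\item[(C)] (Cartan--Brauer--Hua, \cite[(13.17)]{Lam}) A division subring of $D$ which is stable under conjugation by $G$ is central or equals $D$.
\end{itemize}

\begin{lemm}
\label{lemm:dense}
A noncentral normal subgroup of $G$ containing $k^\times$ is Zariski dense in $D$.
\end{lemm}

\begin{proof}
Its closure in $\GL_n(\bar k)$ is a noncentral normal subgroup containing the scalars, and $\mathrm{PGL}_n(\bar k)$ is simple.
\end{proof}

The next lemma is the only place where the absence of valuations is used directly. It is a variant of Wadsworth's extension criterion \cite{Wadsworth}.

\begin{lemm}
\label{lemm:ring}
Assume that $D$ has no nontrivial valuation. Let $A\subseteq k$ be a subring such that, for every $g\in G$, all ratios of eigenvalues of $g$ are integral over $A$. Then $A$ is an infinite field and $k|A$ is algebraic.
\end{lemm}

\begin{proof}
Let $v$ be a valuation of $\bar k$ which is nonnegative on $A$. Then all eigenvalues of $g\in G$ have the same value, namely
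$$
v_D(g):=v(\Nrd(g))/n.
$$
The map $v_D$ is a homomorphism, and
$$
v_D(1+g)\ge\min(0,v_D(g)),
$$
as one sees from any eigenvalue of $g$. So $v_D$ is a valuation of $D$. It is trivial by assumption, hence $v$ is trivial on $k$ and on $\bar k$.

The integral closure of $A$ in $\bar k$ is the intersection of the valuation rings containing $A$, so it equals $\bar k$. Therefore $A$ is a field and $k|A$ is algebraic. Since $k$ is not algebraic over a finite field, $A$ is infinite.
\end{proof}

\section{Invariant additive subgroups}
\label{sect:additive}

In this section we assume that $D$ has no nontrivial valuation. Put
$$
D_0:=\{x\in D\mid \Trd(x)=0\},\quad W:=D_0/(D_0\cap k),\quad \mathcal E:=\End_k(W).
$$
Let $\Ad(g)\in\mathcal E$ be conjugation by $g\in G$, and let $\ad(x)\in \mathcal E$ be the bracket with $x\in D$.

\begin{prop}
\label{prop:span}
Every element of $\mathcal E$ is a linear combination of the operators $\Ad(g)$, $g\in G$, with integer coefficients.
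\end{prop}

\begin{proof}
These combinations form a subring $R\subseteq\mathcal E$.

\

{\em Step 1. $R$ spans $\mathcal E$ over $k$.}
By Burnside's theorem and the density of $G$, it suffices to recall why $W\otimes_k\bar k$ is an irreducible $\GL_n(\bar k)$-module. Let $e_{ij}$ be the matrix units. A nonzero submodule contains a weight vector, i.e., some $e_{ij}$ with $i\ne j$, or a nonscalar diagonal matrix $h$. We have
$$
\Ad(1+e_{ij})h-h=(h_j-h_i)e_{ij}.
$$
So the submodule contains one, and hence all, of the $e_{ij}$, $i\neq j$. It then contains
$$
\Ad(1+e_{ij})e_{ji}-e_{ji}+e_{ij}=e_{ii}-e_{jj}.
$$

\

{\em Step 2. $R$ has a nonzero two-sided ideal $I$ which is a vector space over an infinite subfield $A\subseteq k$, with $k|A$ algebraic.}
Let $r=\dim_k\mathcal E$ and consider the Capelli polynomial
$$
\kappa(x_1,\dots,x_r;y)=\sum_{\sigma\in\mathfrak S_r}\mathrm{sgn}(\sigma)\,y_0x_{\sigma(1)}y_1\cdots x_{\sigma(r)}y_r .
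$$
It does not vanish identically on $\mathcal E$. Indeed, take for the $x_i$ all matrix units of $\mathcal E$, and for the $y_i$ matrix units such that $y_{i-1}x_iy_i\ne 0$ for all $i$. Then only the term with $\sigma=1$ is nonzero. By Step 1 and multilinearity, $\kappa$ does not vanish identically on $R$.

Let $I$ be the additive group generated by the values of $\kappa$ on $R$. It is a nonzero two-sided ideal of $R$. Consider the ring
$$
A:=\{\lambda\in k\mid \lambda I\subseteq I\}.
$$
Let $z\in R$ and let $s$ be a variable. Since $\kappa$ is alternating in $x_1,\dots,x_r$, we have
$$
\kappa((s+z)x_1,\dots,(s+z)x_r;y)=\det(s+z\mid W)^{\dim W}\,\kappa(x_1,\dots,x_r;y).
$$
Comparing coefficients, we see that the monic polynomial $\det(s+z\mid W)^{\dim W}$ lies in $A[s]$. Thus the eigenvalues of $z$ are integral over $A$. Every ratio of eigenvalues of $g\in G$ equals $1$ or is an eigenvalue of $\Ad(g)$ on $W$. So Lemma~\ref{lemm:ring} applies to $A$.

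\

{\em Step 3. $I=\mathcal E$.}
Let $x\in D\setminus k$ and $z\in I$. The function
$$
\phi(s):=\Ad(1+sx)\,z
$$
is rational in $s$, with denominator $\Nrd(1+sx)$. Since $k|A$ is algebraic, this denominator divides some $q\in A[s]$ with $q(0)\ne0$. The polynomial $q\phi$ maps the infinite field $A$ into the $A$-vector space $I$, so its coefficients lie in $I$. The coefficient of $s$ is
$$
q'(0)z+q(0)\,\ad(x)z.
$$
Hence $\ad(x)z\in I$, for all $x\in D$ and $z\in I$.

By Step 1, the $k$-span of $I$ is a nonzero ideal of $\mathcal E$, so it equals $\mathcal E$. Moreover, $\ad(x)\ne0$ for some $x\in D$, since $\ad(e_{11})e_{12}=e_{12}$. Thus some $u=\ad(x)z$ is nonzero. Scaling $x$, we get $ku\subseteq I$. Then $I$ contains the $k$-span of $RuR$, which is $\mathcal E$.
\end{proof}

\begin{coro}
\label{coro:additive}
Let $L|k$ be a finite field extension. Let $\Xi\subseteq D\otimes_kL$ be an additive subgroup which is stable under conjugation by $G$ and strictly contains $L$. Then
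$$
D_0\otimes l\subseteq\Xi,\quad\text{for some}\quad l\in L^\times.
$$
\end{coro}

\begin{proof}
Choose $\xi=\sum\xi_i\otimes l_i\in\Xi$, where $(l_i)$ is a basis of $L$ over $k$ and $\xi_1\notin k$. There is a $d\in G$ with
$$
d\xi_1d^{-1}-\xi_1\notin k.
$$
Otherwise, for every $d\notin k$, the element $[d,\xi_1]=[1+d,\xi_1]$ would lie in $kd\cap k(1+d)=0$, and $\xi_1$ would be central. Replacing $\xi$ by $d\xi d^{-1}-\xi$, we may assume that all $\xi_i$ lie in $D_0$ and that $\xi_1$ is nonzero in $W$.

Let $f$ be a linear form on $W$ with $f(\xi_1)=1$, and put $l:=\sum f(\xi_i)l_i\neq 0$. For $\eta\in D_0$, the operator $x\mapsto f(x)\eta$ on $W$ is an integer combination of conjugations, by Proposition~\ref{prop:span}. Applying this combination to $\xi$, we get an element of $\Xi$ congruent to $\eta\otimes l$ modulo $L$.
\end{proof}

\section{Colorings}
\label{sect:colorings}

Let $t$ be a central variable, and let $D(t):=D\otimes_kk(t)$, a division algebra with center $k(t)$. Let $b\in D\setminus k$ be separable, with minimal polynomial $p=p_b\in k[t]$. Put
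$$
\mo=\mo_b:=k[t]_{(p)},\quad L:=\mo/p\mo,\quad \Lambda=\Lambda_b:=D\otimes_k\mo\subset D(t).
$$
The operator $\partial x:=xb-bx$ on $D$ is diagonalizable over $\bar k$. Hence
\begin{equation}
\label{eqn:decomp}
D=C\oplus\Pi,\quad C=C_b:=\ker(\partial),\quad \Pi=\Pi_b:=\partial(D),
\end{equation}
and $\partial$ is bijective on $\Pi$. The space $\Pi$ is contained in $D_0$ and is a bimodule over the centralizer $C$.

For $m\ge0$, put
$$
M_m:=D[\eps]/(\eps^{m+1}),
$$
with $\eps$ central. We make $M_m$ a left $D[t]$-module: $D$ acts by left multiplication, and
$$
t\cdot x:=x(b+\eps).
$$
This action extends to $\Lambda$. Since $b$ is separable, $p(b+\eps)$ is the product of $\eps$ and a unit congruent to $p'(b)$ modulo $\eps$. Thus $p^iM_m=\eps^iM_m$.

\begin{lemm}
\label{lemm:module}
\

\begin{enumerate}
\item An element of $\Lambda$ is congruent to $1$ modulo $p$ if and only if it acts trivially on $M_0$. It is a unit if and only if it acts injectively on $M_0$. In particular, $t-a\in\Lambda^\times$ if $a\in D$ is not conjugate to $b$.
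\item The generators of the $D[t]$-module $M_m$ are the elements $x\notin\eps M_m$. The annihilator of such an $x$ is $D[t]P_x$, where
$$
P_x=(t-b_m)\cdots(t-b_0)
$$
and all $b_i$ are conjugate to $b$.
\end{enumerate}
\end{lemm}

\begin{proof}
The algebra $\Lambda/p\Lambda=D\otimes_kL$ is simple and finite-dimensional, so it acts faithfully on $M_0$. The ideal $p\Lambda$ lies in the Jacobson radical of $\Lambda$. Finally, $t-a$ acts on $M_0=D$ by $x\mapsto xb-ax$. This proves (1).

If $x\notin\eps M_m$, then $x,px,\dots,p^mx$ is a left $D$-basis of $M_m$. So $x$ is a generator, and its annihilator is generated by a unique monic polynomial $P_x$, of degree $m+1$. If $y\equiv\eps^iy_0$ modulo $\eps^{i+1}$, with $y_0\in G$, then
$$
(t-y_0by_0^{-1})\cdot y\in\eps^{i+1}M_m.
$$
Hence $x$ is killed by a product of at most $m+1$ factors of this form. This product is a monic left multiple of $P_x$, so it equals $P_x$.
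\end{proof}

From now on we fix a noncentral normal subgroup $N\subseteq G$. Let
$$
\pi:G\to G/N
$$
be the projection, and $Z\subseteq G$ the preimage of the center of $G/N$. This is a normal subgroup containing $Nk^\times$, so it is Zariski dense, by Lemma~\ref{lemm:dense}. We have $G'\subseteq N$ if and only if $Z=G$.

\begin{defn}
\label{defn:color}
The {\em color} of a generator $x\in M_m$ is
$$
\mc(x):=\pi(P_x(0))\in G/N.
$$
\end{defn}

The group $\Lambda^\times$ permutes the generators of $M_m$, since it preserves $pM_m$.

\begin{lemm}
\label{lemm:invariance}
Assume that $b\notin Z$, and let $x$ be a generator of $M_m$. Then
\begin{enumerate}
\item $\mc(fx)=\mc(x)$, for $f\in\mo^\times$;
\item $\mc(dx)=\pi(d)\mc(x)\pi(d)^{-1}$, for $d\in G$;
\item $t-a\in\Lambda^\times$ and $\mc((t-a)x)=\mc(x)$, for $a\in Z$.
\end{enumerate}
\end{lemm}

\begin{proof}
The first two claims follow from $P_{fx}=P_x$ and $P_{dx}=dP_xd^{-1}$.

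Let $a\in Z$. It is not conjugate to $b$, so $t-a\in\Lambda^\times$, and $y:=(t-a)x$ is a generator. The monic polynomial $P_y\cdot(t-a)$ has degree $m+2$ and kills $x$. Hence
\begin{equation}
\label{eqn:exchange}
P_y\cdot(t-a)=(t-a')\cdot P_x,
\end{equation}
for some $a'\in D$.

For $d\in D$, let $S_d:=D[t]/D[t](t-d)$. This is the simple module $D$, with $t$ acting as right multiplication by $d$. Thus $S_d\simeq S_{d'}$ if and only if $d$ and $d'$ are conjugate. If $P=\prod(t-d_i)$, then the composition factors of $D[t]/D[t]P$ are the $S_{d_i}$. Apply this to both sides of \eqref{eqn:exchange}. By Lemma~\ref{lemm:module} and the Jordan--H\"older theorem, $a'$ is conjugate to $a$.

Since $\pi(a)$ is central, we get $\pi(a')=\pi(a)$. The constant terms in \eqref{eqn:exchange} give
$$
P_y(0)\,a=a'\,P_x(0),
$$
and therefore $\mc(y)=\mc(x)$.
\end{proof}

\begin{defn}
\label{defn:relation}
Let $b\in G\setminus Z$ be separable. Let $\Gamma_b\subseteq\Lambda_b^\times$ be the subgroup generated by $G$, $\mo_b^\times$, and all $t-a$ with $a\in Z$. A {\em relation at $b$} is an element $g\in\Gamma_b$ such that
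$$
g\equiv1\pmod{p_b}\quad\text{and}\quad g\notin k(t).
$$
\end{defn}

\begin{prop}
\label{prop:key}
Assume that $D$ has no nontrivial valuation, and let $b\in G\setminus Z$ be separable. Then there is no relation at $b$.
\end{prop}

\begin{proof}
Suppose that $g$ is a relation at $b$.

\

{\em Step 1. $g$ preserves the colors on every $M_m$.}
The group $\Gamma_0$ generated by $\mo^\times$ and the $t-a$, $a\in Z$, is normalized by $G$. So $g=dg_0$, with $d\in G$ and $g_0\in\Gamma_0$. By Lemma~\ref{lemm:invariance},
$$
\mc(gx)=\pi(d)\mc(x)\pi(d)^{-1},
$$
for all $m$ and all generators $x\in M_m$. For $m=0$ we have $gx=x$ and $\mc(x)=\pi(-xbx^{-1})$. Thus $\pi(d)$ commutes with all conjugates of $\pi(b)$. By Lemma~\ref{lemm:module}, it commutes with all colors.

\

{\em Step 2. The leading term of $g$.}
Expand $g$ in a $k$-basis of $D$ containing $1$. The coefficient $f$ of $1$ lies in $\mo^\times$. The other coefficients are divisible by $p$, and are not all zero. Let $m\ge1$ be the minimum of their orders at $p$. Then
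$$
g=f\cdot(1+p^m\xi_0),
$$
where $\xi_0\in\Lambda$ is noncentral modulo $p$.

For $\xi\in\Lambda$, the action of the unit $1+p^m\xi$ on $M_m$ depends only on $\xi$ modulo $p$. Put
$$
\Xi:=\{\xi\in D\otimes_kL\mid 1+p^m\xi\ \text{ preserves the colors on }\ M_m\}.
$$
This is an additive group, since $p^{2m}M_m=0$. By Lemma~\ref{lemm:invariance}, it contains $L$ and is stable under conjugation by $G$. By Step 1, it contains the class of $\xi_0$. Corollary~\ref{coro:additive} gives an $l\in L^\times$ with $D_0\otimes l\subseteq\Xi$.

\

{\em Step 3. The centralizer of $\pi(b)$.}
Let
$$
H:=\{y\in G\mid \pi(y)\ \text{ commutes with }\ \pi(b)\}.
$$
Put $e:=l(b)p'(b)^m\in k(b)^\times$. For $\eta\in D_0$, the operator $1+p^m(\eta\otimes l)$ sends the generator $1\in M_m$ to
$$
x=1+\eps^m\eta e.
$$
Hence $\mc(x)=\mc(1)$. The polynomial $t-b$ acts on $M_m$ as $\partial+\eps$, so
$$
(t-b)^m\cdot x=\eps^my,\quad\text{where}\quad y:=1+\partial^m(\eta)e.
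$$
By \eqref{eqn:decomp}, $y\ne0$. It follows that
$$
P_x=(t-yby^{-1})(t-b)^m\quad\text{and}\quad P_1=(t-b)^{m+1}.
$$
The equality of colors now says that $y\in H$.

Since $\Pi\subseteq D_0$ and $\partial^m(\Pi)e=\Pi$, we obtain $1+\Pi\subseteq H$. Also $C^\times\subseteq H$, so
$$
H\supseteq(1+\Pi)\,C^\times=D\setminus\Pi.
$$
Let $z\in G$. The two proper subspaces $\Pi$ and $z^{-1}\Pi$ do not cover $D$. For $y$ outside both we have $y\in H$ and $zy\in H$, so $z\in H$. Thus $H=G$, i.e., $b\in Z$, a contradiction.
\end{proof}

\section{Construction of relations}
\label{sect:relations}

In this section and the next, we assume that $D$ has no nontrivial valuation. To prove that a separable element $b\in G$ lies in $Z$, we suppose that it does not and exhibit a relation at $b$, contradicting Proposition~\ref{prop:key}. Note that $t\in\mo_b^\times$.

\begin{lemm}
\label{lemm:split}
Let $k$ be large and let $q\in k[u]$ be monic of degree $r$. Then there exist $\lambda_i,\mu_i\in k^\times$ and $s\in k^\times$ such that
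$$
\prod_{i=0}^r(u-\lambda_i)=\prod_{i=0}^r(u-\mu_i)+s\,q(u).
$$
\end{lemm}

\begin{proof}
Choose distinct $\mu_0,\dots,\mu_r\in k^\times$ and put $f:=\prod(u-\mu_i)$. The equations
$$
f(\lambda_i)+s\,q(\lambda_i)=0,\quad i=0,\dots,r,
$$
in the variables $s,\lambda_0,\dots,\lambda_r$ define a scheme which is finite over the $s$-line. It is \'etale over this line at the $k$-point $(0,\mu_0,\dots,\mu_r)$. So the irreducible component through this point is a curve with a smooth $k$-point, and it has infinitely many $k$-points. None of the functions $s$, $\lambda_i$, $\lambda_i-\lambda_j$ ($i\ne j$) vanishes identically on this curve. Choose a $k$-point where all of them are nonzero. There the $\lambda_i$ are $r+1$ distinct roots of the monic polynomial $f+sq$.
\end{proof}

\begin{lemm}
\label{lemm:large}
If $k$ is large, then every separable $b\in G$ lies in $Z$.
\end{lemm}

\begin{proof}
Suppose that $b\notin Z$, and choose $a\in Z\setminus k$. Let $q\in k[u]$ be the minimal polynomial of the class of $ta^{-1}$ in the finite-dimensional $k$-algebra $\Lambda/p\Lambda$. In the notation of Lemma~\ref{lemm:split}, put
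$$
g:=\prod_{i=0}^r\frac{t-\lambda_ia}{t-\mu_ia}=1+\frac{s\,q(ta^{-1})}{\prod_{i=0}^r(ta^{-1}-\mu_i)}\in k(a)(t).
$$
Since $k^\times a\subseteq Z$, we have $g\in\Gamma_b$. The denominator on the right is a unit of $\Lambda$, so $g\equiv1$ modulo $p$. The expansion of $g$ at $t=\infty$ begins with $1+sat^{-1}$, so $g\notin k(t)$. Thus $g$ is a relation at $b$.
\end{proof}

\begin{lemm}
\label{lemm:kummer}
Let $k$ be arbitrary. Every $b$ as in Theorem~\ref{thm:kummer} lies in $Z$.
\end{lemm}

\begin{proof}
In both cases $b$ is separable. Suppose that $b\notin Z$.

\

\noindent
{\em Case 1.} $p=t^2-\alpha t+\beta$. Since $Z$ is Zariski dense, there is an $a\in Z$ with
$$
d:=\alpha-a-\beta a^{-1}\notin k.
$$
We have $\beta a^{-1}\in Z$, and a relation at $b$ is given by
$$
(dt)^{-1}(t-a)(t-\beta a^{-1})=1+(dt)^{-1}p.
$$

\

\noindent
{\em Case 2.} $b^r=\beta\in k$, and $\zeta\in k$ is a primitive $r$-th root of unity. There is an $a\in Z$ with $d:=\beta-a^r\notin k$. A relation at $b$ is given by
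$$
d^{-1}\prod_{i=1}^r(t-\zeta^ia)=1+d^{-1}(t^r-\beta).
$$
\end{proof}

\section{Reflections}
\label{sect:reflections}

In degrees $3$ and $4$ we obtain relations indirectly, from elements which act on $M_0$ as reflections. The following lemma does not involve $N$.

\begin{lemm}
\label{lemm:reflection}
Let $w\in D\setminus k$ be separable. Let $\Delta\subseteq\Lambda_w^\times$ be a subgroup containing
\begin{itemize}
\item the group $G$,
\item an element $t-a$, with $a\in D\setminus k$, and
\item an element $\sigma$ which acts on $M_0=C_w\oplus\Pi_w$ as the identity on $\Pi_w$ and as multiplication by some $\rho\in k(w)\setminus\{1\}$ on $C_w$.
\end{itemize}
Then $\Delta$ contains an element $g\notin k(t)$ with $g\equiv1$ modulo $p_w$.
\end{lemm}

\begin{proof}
Write $C=C_w$ and $\Pi=\Pi_w$. By (C), we may replace $a$ by a conjugate and assume that $a\notin C$. Then $y:=(w-a)^{-1}\notin C$. The element $h:=y(t-a)\in\Delta$ acts on $M_0=D$ by
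$$
x\mapsto y(xw-ax)=x+y\,[x,w].
$$
It fixes $C$ pointwise. If it preserved $\Pi$, we would have $y\Pi\subseteq\Pi\subseteq D_0$. Then
$$
0=\Trd(y[x,w])=\Trd([w,y]x),\quad\text{for all}\quad x\in D,
$$
contrary to $y\notin C$. So $h\Pi\ne\Pi$.

Both $\sigma$ and $h\sigma h^{-1}$ act as $\rho$ on $C$ and trivially on $D/C$. Their fixed spaces $\Pi$ and $h\Pi$ are different. Hence $\tau:=h\sigma h^{-1}\sigma^{-1}$ acts on $D$ as $1+\theta$, where
\begin{equation}
\label{eqn:theta}
\theta\ne0,\quad \theta(D)\subseteq C,\quad\theta(C)=0.
\end{equation}
The conjugates
$$
\tau_e:=e\tau e^{-1}\in\Delta,\quad e\in k(w)^\times,
$$
act by operators of the same form, and any two such operators commute. By Lemma~\ref{lemm:module}, the commutators $\tau_e\tau_{e'}\tau_e^{-1}\tau_{e'}^{-1}$ are congruent to $1$ modulo $p_w$. We claim that one of them is not in $k(t)$.

Assume otherwise. These commutators have reduced norm $1$, so they are $n$-th roots of unity. By (F), they are all equal to $1$. So the $\tau_e$ lie in a commutative subfield of $D(t)$ containing $k(t)$. They are roots of one polynomial over $k(t)$, hence finite in number. By (F) again, $\tau_e=\tau$ for all $e$.

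Thus $\theta$ commutes with left multiplication by $w$. It also commutes with right multiplication by $w$, which is the action of the central element $t$. Therefore
$$
\theta([x,w])=[\theta(x),w]=0,\quad\text{for all}\quad x\in D.
$$
So $\theta$ vanishes on $\Pi$ as well as on $C$, contradicting \eqref{eqn:theta}.
\end{proof}

\begin{lemm}
\label{lemm:three}
Let $n=3$ and let $a\in Z\setminus k$ be separable. Then $1-a\in Z$.
\end{lemm}

\begin{proof}
Suppose that $b:=1-a\notin Z$. We have $C_b=k(a)=k(b)$. Over $\bar k$ we may write $a=\mathrm{diag}(a_1,a_2,a_3)$, and then $\Pi_b\otimes_k\bar k$ is spanned by the $e_{ij}$, $i\ne j$. The element $t-a\in\Gamma_b$ acts on $M_0$ by
$$
x\mapsto x-xa-ax,
$$
so it multiplies $e_{ij}$ by $1-a_i-a_j$. Put
$$
d:=1-\Trd(a)+a=2-\Trd(a)-b,
$$
with eigenvalues $d_1,d_2,d_3$. For $\{i,j,l\}=\{1,2,3\}$ we have
$$
1-a_i-a_j=d_l=\frac{\Nrd(d)}{d_id_j}.
$$
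The polynomial $2-\Trd(a)-t\in\mo_b^\times$ acts on $M_0$ as right multiplication by $d$. Hence
$$
\sigma:=\Nrd(d)^{-1}\,d\,(t-a)\,(2-\Trd(a)-t)\in\Gamma_b
$$
acts as the identity on $\Pi_b$. On $C_b$ it acts as multiplication by
$$
\rho=\Nrd(d)^{-1}d^2(1-2a)\in k(b).
$$
Since $d\notin k$, we have $\sigma\notin k(t)$. If $\rho=1$, then $\sigma$ is a relation at $b$. If $\rho\ne1$, then Lemma~\ref{lemm:reflection}, with $w=b$ and $\Delta=\Gamma_b$, provides one.
\end{proof}

\begin{lemm}
\label{lemm:four}
Let $b\in G$ be separable of degree $4$ over $k$, and assume that $k(b)$ contains a quadratic extension $F$ of $k$. Then $b\in Z$.
\end{lemm}

\begin{proof}
Suppose that $b\notin Z$. Write $F=k(w)$, and let $z\mapsto\bar z$ be its nontrivial automorphism over $k$. By Lemma~\ref{lemm:kummer}, $F^\times\subseteq Z$.

The minimal polynomial of $b$ over $F$ has the form
$$
q=q_0-wq_1,\quad q_0,q_1\in k[t],
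$$
where $q_0$ is monic of degree $2$ and $q_1\ne0$ has degree at most $1$. The nonconstant function
$$
\varphi:=q_0/q_1\in\mo_b
$$
satisfies $\varphi(b)=w$. So the substitution $t\mapsto\varphi$ defines an embedding
$$
\varphi^*:\Lambda_w\hookrightarrow\Lambda_b.
$$
It maps $p_w\Lambda_w$ into $p_b\Lambda_b$, and noncentral elements to noncentral elements.

The pairs $(z,\bar z)$, $z\in F$, are Zariski dense in $\bar k^2$. So there is a $z\in F$ with $q_1(z)\ne0$ and $\varphi(z)\ne\varphi(\bar z)$, i.e.,
$$
a:=\varphi(z)\in F\setminus k.
$$
We have $a\ne w,\bar w$, because $q$ and $\bar q$ have no roots in $F$. Thus $t-a\in\Lambda_w^\times$. The quadratic polynomial $q_0-aq_1\in F[t]$ has the root $z$, so
$$
\varphi^*(t-a)=(t-z)(t-z')/q_1,\quad\text{for some}\quad z'\in F.
$$
This element lies in $\Gamma_b$. Hence the group $\Delta$ generated by $G$ and $t-a$ satisfies $\varphi^*(\Delta)\subseteq\Gamma_b$.

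For $x\in\Pi_w$ we have $xw=\bar wx$. So $t-a$ acts as left multiplication by $\bar w-a$ on $\Pi_w$, and by $w-a$ on $C_w$. Lemma~\ref{lemm:reflection} applies to $\Delta$, with
$$
\sigma=(\bar w-a)^{-1}(t-a),\quad \rho=(w-a)/(\bar w-a).
$$
If $g\in\Delta$ is the resulting element, then $\varphi^*(g)$ is a relation at $b$.
\end{proof}

\section{Proof of the main theorem}
\label{sect:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $v$ be a nontrivial valuation of $D$. The normal subgroups $N_\gamma$ in \eqref{eqn:cong} are noncentral. Indeed, take $x\notin k$ and $z\in G$ with $v(z)$ sufficiently large. Then $1+z$ and $1+zx$ lie in $N_\gamma$, and they are not both central. A given nontrivial element of $G'$ lies outside $N_\gamma$, for large $\gamma$. So (V) excludes (A).

Now assume that $D$ has no nontrivial valuation. Let $N$ and $Z$ be as in Section~\ref{sect:colorings}. We have to show that $Z=G$.

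\

\noindent
{\em Case 1. $k$ is large, or $n=2$.}
A general element of $D$ is separable, so it lies in $Z$, by Lemma~\ref{lemm:large} or Lemma~\ref{lemm:kummer}. We conclude by (G).

\

\noindent
{\em Case 2. $n=3$.}
By (C), it suffices to show that $Z\cup\{0\}$ is closed under addition. Let $x,y\in Z$, with $x+y\ne0$. If $x^{-1}y$ is separable, then
$$
x+y=x(1+x^{-1}y)\in Z,
$$
by Lemma~\ref{lemm:three} and the inclusion $k^\times\subseteq Z$. For arbitrary $x,y$, consider
$$
x^{-1}z,\quad y^{-1}z,\quad (x+z)^{-1}(y-z)=(x+z)^{-1}(x+y)-1.
$$
Each of these depends birationally on $z\in D$, so all three are nonzero and separable for general $z$. Since $Z$ is Zariski dense, we can choose such a $z$ in $Z$. Then $x+z$ and $y-z$ lie in $Z$, and so does their sum $x+y$.

\

\noindent
{\em Case 3. $n=4$.}
Let $w\in D$ be separable of degree $2$ over $k$. Over $\bar k$, the spaces $C_w$ and $\Pi_w$ consist of the block diagonal and the block antidiagonal matrices, with blocks of size $2$. A general $b\in C_w$ has four distinct eigenvalues. Then $k(b)$ is a separable maximal subfield, and it contains $w$. By Lemma~\ref{lemm:four} and (G),
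\begin{equation}
\label{eqn:central}
C_w^\times\subseteq Z,\quad\text{for every separable quadratic}\quad w\in D.
\end{equation}

By a theorem of Albert \cite[Chapter XI, Theorem 9]{Albert}, every central division algebra of degree $4$ has a maximal subfield which is Galois with group $(\mathbb Z/2)^2$. So such a $w$ exists, and we fix one. Over $\bar k$, an element $j\in\Pi_w$ and its square have the form
$$
j=\begin{pmatrix}0&X\\Y&0\end{pmatrix},\quad j^2=\begin{pmatrix}XY&0\\0&YX\end{pmatrix}.
$$
For general $j$, the element $j^2$ is diagonalizable with exactly two eigenvalues, i.e., it is separable of degree $2$. It commutes with $1+j$, so $1+j\in Z$, by \eqref{eqn:central}. A general element of $D=C_w\oplus\Pi_w$ can be written as $c(1+j)$, with $c\in C_w^\times$ and $j\in\Pi_w$ general. Hence it lies in $Z$, and we conclude by (G).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:local}]
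Let $K$ be the fixed field, in a separable closure of $k$, of a Sylow $\ell$-subgroup of the absolute Galois group. Its finite subextensions have degree prime to $\ell$ over $k$, so $D_K:=D\otimes_kK$ is a division algebra. A valuation of $D_K$ is trivial on $D$, and hence on $D_K$, all of whose elements are algebraic over $k$. The field $K$ is large \cite{CT}, \cite{Jarden}. By Theorem~\ref{thm:main}, $h$ is a product of conjugates of $g^{\pm1}$ in $D_K^\times$. The conjugating elements are defined over a finite subextension $k'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kummer}]
Let $G^+$ be the subgroup generated by the commutators $c(x):=bxb^{-1}x^{-1}$. It is normal, since $xc(y)x^{-1}=c(x)^{-1}c(xy)$. If it were central, the $c(x)$ would be $n$-th roots of unity. They would then equal $1$, by (F), contrary to $b\notin k$. For every noncentral normal subgroup $N$, Lemma~\ref{lemm:kummer} shows that $b$ is central modulo $N$, i.e., $G^+\subseteq N$.
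\end{proof}

\begin{exam}
\label{exam:surface}
Let $S$ be a smooth projective surface over the algebraic closure $\mathbb F$ of a finite field, and put $k=\mathbb F(S)$. Let $\alpha\in\Br(S)$ have order $n>1$, prime to the characteristic. Classes of every such order exist on the square of an ordinary elliptic curve. The division algebra $D$ representing $\alpha$ over $k$ has degree $n$, since period equals index for such classes \cite{deJong}.

The algebra $D$ has no nontrivial valuation. Indeed, such a valuation would restrict to a nontrivial valuation of $k$. Its residue field has transcendence degree at most $1$ over $\mathbb F$, and hence trivial Brauer group. Since $S$ is proper, $\alpha$ extends over the valuation ring. So $D$ splits over the henselization. But a valued division algebra remains a division algebra over the henselization of its center \cite{Morandi}.

Thus (A) holds for $D$ when $n\le4$. When $n$ is any power of a prime $\ell$, it holds for the algebra $D_K$ from the proof of Corollary~\ref{coro:local}.
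\end{exam}

\begin{rema}
\label{rema:limit}
Largeness is used only through Lemma~\ref{lemm:split}. So Problem~\ref{prob:main} has a positive answer, in all degrees, over every field satisfying the conclusion of that lemma. For $k=\mathbb Q$, this conclusion would imply that the shifts $\alpha-\lambda$, $\lambda\in\mathbb Q$, of any irrational algebraic number $\alpha$ are multiplicatively dependent. That question was raised in \cite{DD}.
\end{rema}

\end{document}
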